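\documentclass[a4paper]{report}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmlor}{Theorem~\ref{thm:lorentz}}
\newtheorem*{thmrunge}{Theorem~\ref{thm:runge}}
\newtheorem*{thmriem}{Theorem~\ref{thm:riem}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}

\title{Einstein metrics on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}{\large\bf Abstract}\end{center}

In this paper we show that Einstein's equation puts no restriction on the
topology of a non-compact manifold. On a connected open manifold of
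dimension at least four there is a Riemannian metric with
$\Ric(g)=\lambda g$ for every real $\lambda$, and every Lorentzian metric
is homotopic to a solution of the same equation. In particular every such
manifold has a Ricci-flat metric and underlies a vacuum spacetime. In the
Riemannian case we also prove a Runge type approximation theorem. The
metrics are in general necessarily incomplete.

\tableofcontents

\chapter*{Introduction}
\addcontentsline{toc}{chapter}{Introduction}

This paper is concerned with the question of which manifolds carry an
Einstein metric, that is, a metric with
\[ \Ric(g)=\lambda g \]
for a constant $\lambda$. Every surface does. In higher dimensions there
are obstructions, such as the Hitchin-Thorpe inequality for closed
four-manifolds, and the theorems of Myers and Cheeger-Gromoll for complete
metrics with $\lambda\geq0$ (see Besse~\cite{Bes}). These rely on
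compactness or completeness, and they leave open whether the equation by
itself restricts the topology. To isolate this question one takes an
\emph{open} manifold, by which we mean one that is connected, non-compact
and without boundary, and one does not ask for completeness.

For curvature inequalities the answer comes from Gromov's
h-principle~\cite{Gro}. It gives on every open manifold a metric whose
curvature is as close as we like to a prescribed constant.
Lohkamp~\cite{Loh} showed that negative Ricci curvature is unobstructed
even on closed manifolds of dimension at least three. Gromov's method
needs solutions that can be deformed locally, and it does not apply to
Riemannian Einstein metrics, which are real analytic~\cite{DK}. For these
there is a local existence theory due to Gasqui~\cite{Gas} and
DeTurck~\cite{DeT}, an existence theorem near a hypersurface due to
Koiso~\cite{Koi}, and a deformation theory on manifolds with boundary due
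to Anderson~\cite{And}. One can also pull back a known metric by an
immersion, so that by Hirsch~\cite{Hir} a parallelisable open manifold has
a flat metric. None of this applies to a general open manifold, for
instance to the complement of a point in an arbitrary closed manifold.

The same question arises in relativity, where the topological restrictions
on a spacetime were studied by Geroch~\cite{Ger} (see also
Geroch-Horowitz~\cite{GH}). Every open manifold has a Lorentzian metric,
and an open spin four-manifold has a flat one because it is
parallelisable. The general source of vacuum solutions is the Cauchy
problem~\cite{CB}, but it only produces manifolds of the form $S\times\R$.

We will show that in dimension at least four there is no restriction in
either signature. An open manifold can be squeezed into a neighbourhood of
a union of hypersurfaces, so it is enough to solve the equation near such
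a union. Along a hypersurface the metric has to satisfy the constraint
equations. Corvino~\cite{Cor}, Corvino-Schoen~\cite{CS} and
Chru\'sciel-Delay~\cite{CD} showed that these can be solved with control
of supports, up to a finite dimensional obstruction. The quadratic part of
the obstruction is a moment map (see Arms-Marsden-Moncrief~\cite{AMM}).
Czimek-Rodnianski~\cite{CR} discovered that this quadratic part can be
used to cancel the obstruction, and Mao-Oh-Tao~\cite{MOT} gave a version
of this based on Bogovskii's operator. Our local construction is an
adaptation of theirs.

The two signatures then present different difficulties. In the Lorentzian
case solutions of the constraints are easy to evolve and to glue, but only
one sign of the energy can be cancelled. We obtain this sign by applying
Gromov's theorem to an energy inequality. In the Riemannian case both
signs are available, but smooth data cannot be evolved. Instead we regard
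the failure of the equation as a stress tensor on a closed manifold. If it
vanishes on a hypersurface then the two sides are separately in
equilibrium, and we show that they can be moved apart, leaving an Einstein
metric in the gap. We do not treat signatures with at least two time and
two space directions.

\subsection*{Chapter summary}

Chapter~\ref{chap:constraints} deals with the constraint equations. We
first solve them locally up to the finite dimensional obstruction, and in
Section~\ref{sec:waves} we remove the obstruction by adding compactly
supported waves. In Section~\ref{sec:patch} we combine the local
solutions.

In Chapter~\ref{chap:lorentz} we solve the Lorentzian equation near a
union of spacelike simplices, first near their boundaries and then across
their interiors. The result is the following.

\begin{thmlor}
Let $M$ be an open manifold of dimension $n\geq4$ and let $\lambda\in\R$.
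Every Lorentzian metric $g_0$ on $M$ is homotopic to a Lorentzian metric
$g$ with $\Ric(g)=\lambda g$. If $g_0$ is time-orientable then $g$ can be
chosen to admit a function with timelike gradient.
\end{thmlor}

\noindent An open manifold has a nowhere vanishing vector field, so it
follows that $M$ underlies a vacuum spacetime without closed causal
curves.

In Chapter~\ref{chap:riem} we turn to Riemannian metrics. We say that a
metric has \emph{no Killing germs} if no open subset carries a non-zero
Killing field. The main step is to extend such a metric across a sphere
after a small perturbation, and this leads to

\begin{thmrunge}
Let $M$ be an open manifold of dimension $n\geq4$, and let $W\subset M$ be
a compact connected set such that $M\setminus W$ has no relatively compact
component. Let $g$ be a Riemannian metric near $W$ with
$\Ric(g)=\lambda g$ and with no Killing germs. Then $g$ is a limit on $W$,
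together with all derivatives, of Riemannian metrics on $M$ satisfying the
same equation.
\end{thmrunge}

\noindent Starting from a suitable metric on a ball we obtain

\begin{thmriem}
For every $\lambda\in\R$, every open manifold of dimension $n\geq4$ has a
Riemannian metric with $\Ric(g)=\lambda g$.
\end{thmriem}

\chapter{The constraint equations}\label{chap:constraints}

In this chapter we construct solutions of the constraints in both
signatures. Section~\ref{sec:data} fixes the notation. The methods of
Sections~\ref{sec:linear} and~\ref{sec:waves} come from~\cite{CR}
and~\cite{MOT}. We give proofs, since we need all dimensions and both
signs.

\section{Initial data}\label{sec:data}

Fix $n\geq4$, $\lambda\in\R$ and $p>n$, and write $m=n-1$. Metrics are
smooth unless we say otherwise, and \emph{Einstein} always means
$\Ric(g)=\lambda g$. This is equivalent to the vanishing of the divergence
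free tensor
\[ T(g)=\Ric(g)-\tfrac12R_g\,g+\tfrac{n-2}{2}\lambda g. \]
A statement holds \emph{near} a set if it holds on an open neighbourhood
of it.

Let $S$ be a two-sided hypersurface on which $g$ induces a Riemannian
metric. In Gaussian coordinates we have $g=\varsigma\,dt^2+h_t$, where
$\varsigma=1$ in the Riemannian case and $\varsigma=-1$ in the Lorentzian
case. The \emph{data} of $g$ on $S$ are the pair
$(h,A)=(h_t,\frac12\partial_th_t)|_{t=0}$. Define $\Phi=(\Phi_0,\Phi_1)$
by
\[ \begin{aligned}
\Phi_0(h,A)&=R_h+\varsigma\big(|A|^2-(\tr A)^2\big)-(n-2)\lambda,\\
\Phi_1(h,A)&=\dv A-d\tr A.
\end{aligned} \]
The Gauss and Codazzi equations say that
\begin{equation}\label{eq:gauss}
\Phi_0=-2\varsigma\,T(\partial_t,\partial_t),\qquad
\Phi_1=T(\partial_t,\cdot)|_{TS}.
\end{equation}
The \emph{constraints} are the equations $\Phi=0$.

Fix $\psi\in C_c^\infty(-1,1)$ with values in $[0,1]$ and equal to $1$
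near $0$. If $(a,b)$ is a compactly supported pair of symmetric tensors on
$S$ with $h+a>0$, then for small $s$ the metric
\begin{equation}\label{eq:realise}
g+\psi(t/s)(a+2tb)
\end{equation}
has data $(h+a,A+b)$.

By \emph{rescaling by $r$} we mean replacing $(h,A,\lambda)$ by
$(r^{-2}h,r^{-1}A,r^2\lambda)$, and local coordinates $x$ by $x/r$. This
multiplies the components of $h$, $A$ and $\Phi$ by $1$, $r$ and $r^2$
respectively. The local results below only involve differences of values
of $\Phi$, so they do not depend on $\lambda$.

\section{Solving modulo the cokernel}\label{sec:linear}

Let $B\subset\R^m$ be an open ball, $e$ the Euclidean metric, and
$d_0=(e,0)$. For $w=(a,b)$ and $f=(f_0,f_1)$ on $B$ write
\[ \|w\|_k=\|a\|_{W^{k+2,p}}+\|b\|_{W^{k+1,p}},\qquad
|f|_k=\|f\|_{W^{k,p}}. \]
Since $p>m$, the map $w\mapsto\Phi(d_0+w)$ is smooth near $0$ in these
norms for each $k\geq0$. We expand it as
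\[ \Phi(d_0+w)=\Phi(d_0)+Lw+Q(w,w)+O(\|w\|_k^3), \]
where $Q$ is a symmetric bilinear differential operator with constant
coefficients. With the invertible substitution $\bar a=a-(\tr a)e$ we have
\[ L(a,b)=(\partial_i\partial_j\bar a_{ij},\ \partial_i\bar b_{ij}). \]
Let $\A$ be the space of pairs $(\ell,X)$, where $\ell$ is an affine
function and $X$ is a Euclidean Killing field. We regard its elements as
affine maps $\R^m\to\R^{1+m}$. For compactly supported $f$ define
$\pi(f)\in\A^*$ by
\[ \pi(f)(\ell,X)=\int\big(\ell f_0+f_1(X)\big)\,dx. \]
Let $B_0$ be an open ball with $\overline{B}_0\subset B$. Elements of $\A$
are determined by their restrictions to $B_0$, so there is a linear map
$\zeta:\A^*\to C_c^\infty(B_0)$ with $\pi\zeta=\mathrm{id}$.

\begin{lem}\label{lem:linear}
There is a linear operator $G$ on $C_c^\infty(B)$ such that
\[ LGf=f-\zeta\pi(f),\qquad
\supp Gf\subset\conv(\supp f\cup\overline{B}_0). \]
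Its two components are pseudodifferential operators of orders $-2$ and
$-1$.
\end{lem}

\begin{proof}
We use Bogovskii's operator $\mathcal{B}$ (see~\cite{Bog},~\cite{CM}). It
is a pseudodifferential operator of order $-1$ from functions to vector
fields, it has the stated support property, and
$\dv\mathcal{B}\phi=\phi$ whenever $\int\phi=0$. After subtracting
$\zeta\pi(f)$ we may assume that $\pi(f)=0$.

The vector field $v=\mathcal{B}f_0$ has $\int v_j=-\int x_jf_0=0$. We let
$\bar a$ be the symmetric part of $(\mathcal{B}v_j)_i$.

Write $f_1=\sum\phi_j\,dx_j$ and $c_{ij}=(\mathcal{B}\phi_j)_i$, so that
$\partial_ic_{ij}=\phi_j$. The matrix $\int c_{ij}=-\int x_i\phi_j$ is
symmetric, so the skew part $\omega$ of $c$ has integral zero. Put
$d_{kij}=(\mathcal{B}\omega_{ij})_k$ and
\[ \bar b_{ij}=c_{ij}-\omega_{ij}+\partial_k(d_{ikj}+d_{jki}). \]
This is symmetric. Since $\partial_id_{ikj}=\omega_{kj}$ and $d_{jki}$ is
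skew in $k,i$, we get $\partial_i\bar b_{ij}=\phi_j$.
\end{proof}

\begin{lem}\label{lem:modulo}
For each $k\geq0$ there are $\epsilon,C>0$ with the following property.
Let $w$ be smooth on $\overline{B}$ and $f\in C_c^\infty(B)$, with
$\|w\|_k,|f|_k<\epsilon$. Then there are $z\in\A^*$ and a smooth $u$
supported in $\conv(\supp f\cup\overline{B}_0)$, such that
\begin{gather*}
\Phi(d_0+w+u)=\Phi(d_0+w)+f-\zeta(z),\\
\|u\|_k\leq C|f|_k,\qquad |z-\pi(f)|\leq C(\|w\|_k+|f|_k)|f|_k.
\end{gather*}
Moreover $z$ depends continuously on $(w,f)$ in these norms.
\end{lem}

\begin{proof}
The local operator $N(u)=\Phi(d_0+w+u)-\Phi(d_0+w)-Lu$ vanishes at $0$,
and its derivative at $u$ has norm $O(\|w\|_k+\|u\|_k)$. For small
$\epsilon$ the map $v\mapsto f-N(Gv)$ is therefore a contraction of the
ball $|v|_k\leq2|f|_k$. Its iterates $v_i$, starting from $0$, are smooth
and supported in the given convex hull. Let $v$ be their limit, $u=Gv$ and
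$z=\pi(v)$. This gives everything except the smoothness of $u$.

For $u=(a,b)$ write $Du=(\partial^2a,\partial b)$. Then
\[ N(u)=c(x,a)Du+F(x,a,\partial a,b), \]
with $c,F$ smooth and $\sup|c|=O(\epsilon)$ along the iteration. The
operator $DG$ has order $0$, and its commutator with a derivative of order
$j$ has order $j-1$. Since $W^{j,p}$ is an algebra for $j\geq1$, we obtain
\[ \sum_{|\beta|=j}|\partial^\beta v_{i+1}|_0\leq
C_0\epsilon\sum_{|\beta|=j}|\partial^\beta v_i|_0+C_j. \]
Here $C_0$ is independent of $j$, and $C_j$ depends on $w$, $f$ and a
bound for $|v_i|_{j-1}$. If $C_0\epsilon<1$, then induction on $j$ bounds
the $v_i$ in every $W^{j,p}$.
\end{proof}

\section{Waves and their charges}\label{sec:waves}

\begin{defn}
A \emph{wave} is a smooth compactly supported solution of $Lu=0$ on $\R^m$
whose moments of degree at most $2$ vanish. Its \emph{charge} is
$\pi Q(u,u)$. An element of $\A^*$ is \emph{attainable} in an open set $O$
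if it lies in the interior of the convex cone spanned by the charges of
finitely many waves with disjoint supports in $O$.
\end{defn}

For $x\in\R^m$ and $v=(v_0,v_1)\in\R^{1+m}$ let $q_{x,v}\in\A^*$ be the
functional $Z\mapsto v\cdot Z(x)$.

\begin{lem}\label{lem:charges}
There is a $\kappa>0$, depending only on $n$, such that $q_{x,v}$ is
attainable in $O$ whenever $x\in O$ and $|v_1|<-\kappa v_0$. If
$\varsigma=1$, then $0$ is attainable in every non-empty open set.
\end{lem}

\begin{proof}
Let $\Pi_{ij}=e_{ij}\Delta-\partial_i\partial_j$. For a compactly
supported symmetric tensor $\phi$ put
\[ a_{ij}=\Pi_{ik}\Pi_{jl}\phi_{kl}-\tfrac1{m-1}\Pi_{ij}\Pi_{kl}\phi_{kl}.
\]
Then $a$ is trace free and divergence free, and its moments of degree at
most $3$ vanish. The symbol of this operator is non-zero because $m\geq3$,
so we can fix such an $a\neq0$.

Suppose that $a$ and $b$ are compactly supported, trace free and
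divergence free. Then $u=(a,b)$ satisfies $Lu=0$, and for a constant
vector $X$ we have
\begin{equation}\label{eq:energy}
\begin{aligned}
\int Q_0(u,u)&=-\frac14\int|\nabla a|^2+\varsigma\int|b|^2,\\
\int Q_1(u,u)(X)&=-\frac12\int\langle b,\partial_Xa\rangle.
\end{aligned}
\end{equation}
The first formula is the second variation of the total scalar curvature at
a flat metric. The second is the quadratic part of the identity
\[ \int\Phi_1(X)\,dV_h=-\frac12\int\langle A-(\tr A)h,\mathcal{L}_Xh\rangle
\,dV_h. \]
Apply this to the waves $u=(a,\partial_Ya)$ for small $Y\in\R^m$. The form
$\int\langle\partial_Ya,\partial_Xa\rangle$ is positive definite. So,
allowing multiples of these waves, the vector $\int Q(u,u)$ takes every
value in some cone $V=\{|v_1|<-\kappa v_0\}$. If $\varsigma=1$ then a
multiple of the wave $(0,a)$ also gives the value $(1,0)$.

If a wave $(a,b)$ has $\int Q=v$, then the waves
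\[ \Big(r^{1-m/2}a\big(\tfrac{\cdot-x}{r}\big),\
r^{-m/2}b\big(\tfrac{\cdot-x}{r}\big)\Big) \]
have supports shrinking to $x$ and charges tending to $q_{x,v}$ as
$r\to0$. Let $\mathcal{C}$ be the convex cone spanned by these limits, for
$x\in O$. An interior point of $\mathcal{C}$ is interior to the cone
spanned by finitely many of them. This persists when we move the points
$x$ slightly to make them distinct, and replace the limits by actual
charges. Hence interior points of $\mathcal{C}$ are attainable.

Let $x\in O$ and $v\in V$, and suppose that $q_{x,v}$ is not an interior
point. Then there is a non-zero $Z\in\A$ with $v'\cdot Z(x')\geq0$ on
$O\times V$, and with equality at $(x,v)$. As $V$ is open, $Z(x)=0$. Each
affine function $v'\cdot Z$ then has an interior minimum at $x$, so it
vanishes identically. This gives $Z=0$, a contradiction.

Finally let $\varsigma=1$, and let $Z=(\ell,X)$ be non-negative on
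$\mathcal{C}$. Using $v=(\pm1,0)$ we get $\ell=0$, and then using $v\in V$
we get $X=0$. Therefore $\mathcal{C}=\A^*$.
\end{proof}

\begin{prop}\label{prop:local}
Let $q$ be attainable in an open set $O\subset B$. There are a compact set
$K\subset O$ and a $\rho>0$ such that for each $R$ there are $r_0,C>0$
with the following property. Let $0<r<r_0$, let $w$ be smooth on
$\overline{B}$ and let $f\in C_c^\infty(B)$. Suppose that
\[ \|w-rw_1\|_0<Rr^2,\qquad |f|_0<Rr^2,\qquad |r^{-2}\pi(f)-q|<\rho, \]
for some $w_1$ with affine components and $\|w_1\|_0<R$. Then there is a
smooth $u$, supported in $\conv(\supp f\cup K)$, with $\|u\|_0\leq Cr$ and
\[ \Phi(d_0+w+u)=\Phi(d_0+w)+f. \]
\end{prop}

\begin{proof}
Let $u_i$ be the waves in the definition, with charges $q_i$. These span
$\A^*$, and $q$ is a combination of them with positive coefficients. For
some $\rho>0$ there are therefore affine functions $c_i$, positive on the
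ball $|y|\leq2\rho$ in $\A^*$, with $\sum c_i(y)q_i=q+y$. Since the
supports are disjoint, $u_y=\sum\sqrt{c_i(y)}\,u_i$ is a wave with charge
$q+y$. Choose $\overline{B}_0\subset O$, and let $K$ be the union of
$\overline{B}_0$ and the supports of the $u_i$.

Define
\[ \begin{aligned}
f_y&=f+\Phi(d_0+w)-\Phi(d_0+w+ru_y)\\
&=f-r^2Q(u_y,u_y)-2r^2Q(w_1,u_y)+O(r^3).
\end{aligned} \]
The moment condition gives $\pi Q(w_1,u_y)=0$. We apply
Lemma~\ref{lem:modulo} with $k=0$ to $w+ru_y$ and $f_y$, which have norms
$O(r)$ and $O(r^2)$. It gives a correction $u'_y$, and an obstruction
$z(y)$ which is continuous in $y$ and satisfies
\[ r^{-2}z(y)=r^{-2}\pi(f)-q-y+O(r). \]
For small $r$ the map $y\mapsto y+r^{-2}z(y)$ preserves the ball
$|y|\leq2\rho$. At a Brouwer fixed point we have $z(y)=0$, and
$u=ru_y+u'_y$ is the required solution.
\end{proof}

\section{Patching}\label{sec:patch}

Let $(h,A)$ be data on a manifold $S$, let $Y_0\subset S$ be compact and
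let $r$ be small. Choose a maximal $r$-separated subset $\{x_i\}$ of
$Y_0$. Choose functions $\chi_i$ supported in the balls $B(x_i,2r)$, with
$\sum\chi_i=1$ near $Y_0$ and $|\nabla^j\chi_i|\leq C_jr^{-j}$, and put
\[ f_i=-\chi_i\Phi(h,A). \]
Taking normal coordinates and rescaling by $r$, we identify $B(x_i,3r)$
with $B=B(0,3)$. In every norm the data become $d_0+O(r)$ and $f_i$
becomes $O(r^2)$, while the transition maps are bounded with all
derivatives. The balls $B(x_i,3r)$ can be divided into $J$ families of
disjoint balls, with $J$ independent of $r$. In the next two proofs we add
the $f_i$ to $\Phi$ one family at a time.

\begin{prop}\label{prop:flexible}
Let $\varsigma=1$, and suppose that $\Phi(h,A)$ has compact support in an
open set $V\subset S$. Then $(h,A)$ can be changed on a compact subset of
$V$ to a solution of the constraints.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:charges} we can use Proposition~\ref{prop:local} with
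$q=0$ and $w_1=0$. It shows that for each $\eta>0$ there is an
$\epsilon(\eta)>0$ such that, if $\|w\|_0,|f|_0<\epsilon(\eta)$, then $f$
can be added to $\Phi(d_0+w)$ by a correction $u\in C_c^\infty(B)$ with
$\|u\|_0<\eta$.

Take $Y_0=\supp\Phi(h,A)$. If the corrections from the $j$th family are
smaller than $\eta_j$, then before the $j$th step we have
\[ \|w\|_0\leq C(r+\eta_1+\dots+\eta_{j-1}) \]
in every ball. Choose $\eta_J,\eta_{J-1},\dots,\eta_1$ and then $r$, in
this order, so that this bound and the $|f_i|_0$ are less than
$\epsilon(\eta_j)$ for each $j$. Then all the steps can be carried out,
and the final value of $\Phi$ is $(1-\sum\chi_i)\Phi(h,A)=0$.
\end{proof}

\begin{prop}\label{prop:thin}
Let $Y$ be a compact subset of an embedded hypersurface $H\subset S$. For
small $r$ there is a smooth pair $(a,b)$, supported within distance $3r$
of $Y\cap\supp\Phi(h,A)$, such that $(h+a,A+b)$ satisfies the constraints
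near $Y$ and
\[ |\nabla^ja|\leq Cr^{2-j},\qquad|\nabla^jb|\leq Cr^{1-j}
\qquad(j=0,1,2), \]
with $C$ independent of $r$.
\end{prop}

\begin{proof}
Take $Y_0=Y\cap\supp\Phi(h,A)$, and choose the normal coordinates so that
the last axis is normal to $H$. For small $r$ the ball $B_0$ with centre
$(0,\dots,0,1)$ and radius $\frac12$ is then disjoint from $Y$ in each
chart. Apply Lemma~\ref{lem:modulo} with $k=2$ to each family in turn. The
corrections are $O(r^2)$, so the data remain $d_0+O(r)$ throughout, and
undoing the rescaling gives the estimates. The final value of $\Phi$ is
$(1-\sum\chi_i)\Phi(h,A)$, plus terms compactly supported in the balls
$B_0$. This vanishes near every point of $Y$.
\end{proof}

\chapter{Lorentzian metrics}\label{chap:lorentz}

In this chapter $\varsigma=-1$. We use the local theory of the Cauchy
problem (see~\cite{CB}) in the following form. Smooth data on $S$ which
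satisfy the constraints are the data of an Einstein metric $-dt^2+h_t$
defined near $S\times\{0\}$. If two metrics of this form are Einstein near
a point of $S$ and have the same data near it, then they agree near that
point.

Sections~\ref{sec:codim2} and~\ref{sec:simplices} treat the boundary and
the interior of a spacelike simplex. Section~\ref{sec:shrink} contains a
topological lemma which we also need in the next chapter, and the theorem
is proved in Section~\ref{sec:hprinciple}.

\section{Sets of codimension two}\label{sec:codim2}

Let $S$ be a two-sided spacelike hypersurface in a Lorentzian manifold
$(M,g)$, and let $Y\subset S$ be compact.

\begin{lem}\label{lem:evolve}
Suppose that the constraints hold near $Y$ in $S$, and let $V$ be a
neighbourhood of $Y\cap\supp T(g)$ in $M$. Then $g$ can be changed on a
compact subset of $V$ to a metric $g'$ which is Einstein near $Y$. The
change can be made arbitrarily small in $C^1$, with second derivatives in
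Gaussian coordinates at most $C(1+\sup_Y|T(g)|)$. Here $C$ depends only on
$C^0$ bounds for $g$ and $g^{-1}$.
\end{lem}

\begin{proof}
Let $\hat g$ be the Einstein metric with the same data, defined near $Y$
in the Gaussian coordinates of $g$. The tangential part of the Ricci
tensor along $S$ is $-\frac\varsigma2\partial_t^2h_t$ plus a function of
the data. Therefore
\[ \hat g-g=-t^2(\Ric(g)-\lambda g)|_{TS}+O(t^3). \]
Take a cut-off function $\phi$ on $S$ which equals $1$ near
$Y\cap\supp T(g)$ and is supported very close to this set, and put
\[ g'=g+\phi\,\psi(t/s)(\hat g-g). \]
Near $Y\cap\supp T(g)$ we have $g'=\hat g$. Near any other point of $Y$
the metric $g$ is already Einstein, so $g'=\hat g=g$ by uniqueness. The
estimates hold once $s$ is small.
\end{proof}

\begin{lem}\label{lem:codim2}
Suppose that $Y$ lies in an embedded hypersurface of $S$, and that $g$ is
Einstein near a closed set $F$. For small $r$ there are metrics $g_r$
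which are Einstein near $F\cup Y$, and agree with $g$ outside
neighbourhoods which shrink to $Y$ as $r\to0$. We have $g_r\to g$ in
$C^1$, and on every compact spacelike hypersurface the data of $g_r$ tend
to those of $g$ in $W^{2,p}\times W^{1,p}$.
\end{lem}

\begin{proof}
Take $(a,b)$ from Proposition~\ref{prop:thin}, and
use~(\ref{eq:realise}) with $s=r$. This changes $g$ by a tensor which is
$O(r)$ in $C^1$ and bounded in $C^2$. Now apply Lemma~\ref{lem:evolve}.
The total change is still bounded in $C^2$ and tends to zero in $C^1$. Its
support shrinks to the compact set $Y\cap\supp T(g)$, which is disjoint
from $F$. The last claim follows by dominated convergence, since $Y$ meets
any hypersurface in a set of measure zero.
\end{proof}

\section{Spacelike simplices}\label{sec:simplices}

With $\kappa$ as in Lemma~\ref{lem:charges}, call a spacelike hyperplane
with unit normal $\nu$ \emph{positive} if
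\[ \big|T(\nu,\cdot)|_{\nu^\perp}\big|<2\kappa\,T(\nu,\nu). \]
By~(\ref{eq:gauss}) the tangent planes of a hypersurface are positive
exactly when $|\Phi_1|<\kappa\Phi_0$. A \emph{simplex} will mean the image
of a closed $m$-simplex under a smooth embedding of a neighbourhood of it
in $\R^m$.

\begin{defn}
A spacelike simplex $\sigma$ in $(M,g)$ is \emph{$\eta$-fillable} if the
data of $g$, on some compact $m$-dimensional neighbourhood of $\sigma$,
have a $W^{2,p}\times W^{1,p}$ open neighbourhood $\mathcal{U}_\sigma$
with the following property. Any smooth data in $\mathcal{U}_\sigma$ which
satisfy the constraints near $\partial\sigma$ can be changed on a compact
subset of the interior of $\sigma$ to a solution on $\sigma$, with the
change in $h$ of size less than $\eta$ in $C^0$.
\end{defn}

\begin{prop}\label{prop:fill}
For any $\eta>0$, a simplex with positive tangent planes can be subdivided
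into finitely many $\eta$-fillable simplices.
\end{prop}

\begin{proof}
Identify the simplex with $\{1\geq x_1\geq\dots\geq x_m\geq0\}$. For an
integer $j$ and $r=1/j$, it is tiled by translates of finitely many fixed
simplices scaled by $r$. Suppose that for every $j$ some tile $\sigma_j$
is not $\eta$-fillable. Passing to a subsequence, we have
$\sigma_j=y_j+r\Delta$ for a fixed simplex $\Delta$ with centroid $0$, and
$y_j\to y$.

Take affine coordinates centred at $y_j$ which are orthonormal for
$h(y_j)$, with convergent linear parts, and rescale by $r$. Then
$\sigma_j$ becomes a simplex $\Delta_j$, and these converge to a simplex
$\Delta_\infty$ with centroid $0$. Choose balls $O$ and $B$ about $0$,
with $\overline{O}$ in the interior of $\Delta_\infty$ and
$\Delta_\infty\subset B$. By Taylor's theorem the rescaled data on
$\overline{B}$ are $d_0+rw_1+O(r^2)$, with $w_1$ affine and bounded.

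Let $f$ be the rescaled $-\Phi$, multiplied by the characteristic function
of $\Delta_j$. In $L^p$ the functions $r^{-2}f$ converge to the constant
$-\Phi(y)$ on $\Delta_\infty$, extended by zero. Since the elements of
$\A$ are affine,
\[ r^{-2}\pi(f)\to q_{0,v},\qquad v=-\mathrm{Vol}(\Delta_\infty)\Phi(y). \]
By positivity $|v_1|<-\kappa v_0$, so $q_{0,v}$ is attainable in $O$.

For a fixed $R$ and large $j$ the inequalities in
Proposition~\ref{prop:local} therefore hold. They are strict, so they also
hold for all data in a $W^{2,p}\times W^{1,p}$ neighbourhood, with $f$
defined from those data. If such data satisfy the constraints near
$\partial\Delta_j$, then $f$ is smooth with compact support in the
interior of $\Delta_j$. By convexity the same is true of the correction
$u$. It solves the constraints on $\Delta_j$ and changes $h$ by $O(r)$.
Thus $\sigma_j$ is $\eta$-fillable for large $j$, which is a
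contradiction.
\end{proof}

\section{Shrinking a closed set}\label{sec:shrink}

\begin{lem}\label{lem:shrink}
Let $E_1,E_2,\dots$ be a locally finite family of relatively compact open
sets in a manifold $M$, each diffeomorphic to $\R^n$. Let
$Z\subset\bigcup E_i$ be closed in $M$ and disjoint from every
$\partial E_i$. Then there are disjoint closed balls $D_i\subset E_i$ and
an embedding $c:M\to M$ with $c^{-1}(Z)\subset\bigcup D_i$. The map $c$ is
isotopic to the identity through embeddings, and is the identity outside
$\bigcup E_i$. If the family is finite then $c$ is a diffeomorphism.
\end{lem}

\begin{proof}
Choose the $D_i$ disjoint from all the $\partial E_j$. Define $Z_0=Z$ and
$Z_i=(Z_{i-1}\setminus E_i)\cup D_i$. These sets are closed and miss all
the boundaries, so $Z_{i-1}\cap E_i$ is compact. By an isotopy with
compact support in $E_i$ we obtain a diffeomorphism $c_i$ with
$c_i(D_i)\supset Z_{i-1}\cap E_i$. Then $c_i^{-1}(Z_{i-1})\subset Z_i$.

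On each compact set the maps $c_1\circ\dots\circ c_i$ are eventually
independent of $i$, and so are the composed isotopies. Let $c$ be the
limit. If $c(x)\in Z$, then $x\in Z_i$ for all large $i$. Since
\[ Z_i\subset\bigcup_jD_j\cup\Big(Z\setminus\bigcup_{j\leq i}E_j\Big), \]
it follows that $x\in\bigcup D_j$.
\end{proof}

Recall also that an open manifold $M$ can be isotoped, through embeddings,
into the complement of any locally finite family of disjoint closed balls.
One joins the balls to infinity by a locally finite family of disjoint
proper rays, and pushes $M$ off these (see~\cite[Section~4.3]{EM}). So if
$M$ is open in Lemma~\ref{lem:shrink}, then there is an embedding
$M\to M\setminus Z$ which is isotopic to the identity.

\section{The h-principle}\label{sec:hprinciple}

\begin{thm}\label{thm:lorentz}
Let $M$ be an open manifold of dimension $n\geq4$ and let $\lambda\in\R$.
Every Lorentzian metric $g_0$ on $M$ is homotopic to a Lorentzian metric
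$g$ with $\Ric(g)=\lambda g$. If $g_0$ is time-orientable then $g$ can be
chosen to admit a function with timelike gradient.
\end{thm}

\begin{proof}
Gromov's theorem (see~\cite{Gro},~\cite[Section~7.2]{EM}) says that on an
open manifold every formal solution of an open, diffeomorphism invariant
differential relation is homotopic to a genuine solution. The existence of
a positive hyperplane is such a relation on $2$-jets of Lorentzian
metrics. The tensor $T$ is a surjective affine function of the second
derivatives of the metric. So, choosing a unit timelike line field
$\pm\nu$ for $g_0$, we get a formal solution over $g_0$ by prescribing
$T=\nu^\flat\otimes\nu^\flat$. Hence $g_0$ is homotopic to a metric $g_1$
with a positive hyperplane at every point. In the time-orientable case we
apply the theorem to pairs consisting of a metric and a function, adding
the open condition that the gradient is timelike.

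The changes we now make to $g_1$ have locally finite supports and can be
taken arbitrarily small in the strong $C^0$ topology. We may therefore
assume that they preserve the homotopy class, the timelike gradient, and
the property of the hypersurfaces below of being spacelike.

Near any point take coordinates $(y,s)\in\R^m\times\R$ in which the plane
$ds=0$ at the origin is positive. For small $\epsilon$ the two discs
\[ s=\pm(\epsilon^2-|y|^2),\qquad|y|\leq2\epsilon, \]
have positive tangent planes. They meet transversally, and their union
contains the boundary of the lens $|s|<\epsilon^2-|y|^2$. Each disc lies
on a small embedded sphere bounding a ball. Cover $M$ by such lenses
$E_i$, so that the discs $S_j$ and the spheres $\Sigma_j\supset S_j$ form
locally finite families. After a small perturbation the spheres are in
general position, and each $\partial S_j$ is transverse to all
intersections of the other spheres. The perturbed lenses still cover $M$
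and are diffeomorphic to $\R^n$.

The other spheres cut $S_j$ into finitely many compact manifolds with
corners. Triangulate each of these smoothly (see~\cite{Joh}), with no
compatibility required between the triangulations, and subdivide using
Proposition~\ref{prop:fill}. This expresses $\bigcup S_j$ as a locally
finite union of fillable simplices $\sigma$, with $\eta$ as small as we
like on each $S_j$. The interior of each simplex meets no other simplex.

List the facets of all the simplices as $Y_1,Y_2,\dots$, and apply
Lemma~\ref{lem:codim2} to each $Y_i$ in turn, with
$F=Y_1\cup\dots\cup Y_{i-1}$. Each step affects only finitely many of the
conditions that the data lie in $\mathcal{U}_\sigma$, so for small $r$ it
preserves them. Each compact set is affected by finitely many steps. We
obtain a metric which is Einstein near every $\partial\sigma$, and whose
data lie in every $\mathcal{U}_\sigma$.

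Now take each $\sigma$ in turn. Change the data in its interior to a
solution of the constraints, realise the change by~(\ref{eq:realise}), and
apply Lemma~\ref{lem:evolve} with $Y=\sigma$. These changes take place
near a compact subset of the interior of $\sigma$, so their supports can
be kept away from the other simplices. The result is a metric $g_2$ which
is Einstein near $\bigcup S_j$.

The closed set $Z=\supp T(g_2)$ is disjoint from every $\partial E_i$. By
Section~\ref{sec:shrink} there is an embedding $\iota:M\to M\setminus Z$
isotopic to the identity. We take $g=\iota^*g_2$, and pull back the time
function if there is one.
\end{proof}

\chapter{Riemannian metrics}\label{chap:riem}

From now on $\varsigma=1$. The Cauchy problem is no longer available, and
in Section~\ref{sec:sphere} we replace it by an implicit function theorem
on a closed manifold. Local symmetries can give rise to a cokernel in this
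problem, so we first show in Section~\ref{sec:killing} that they can be
avoided. The theorems are proved in Section~\ref{sec:runge}.

\section{Killing fields}\label{sec:killing}

Write $\delta^*\alpha$ for the symmetric part of the covariant derivative
of a $1$-form $\alpha$, and $\omega$ for the skew part. The equation
$\delta^*\alpha=k$ is equivalent to the system
\begin{equation}\label{eq:transport}
\begin{aligned}
\nabla_i\alpha_j&=k_{ij}+\omega_{ij},\\
\nabla_i\omega_{jl}&=\nabla_jk_{il}-\nabla_lk_{ij}+(\Rm*\,\alpha)_{ijl},
\end{aligned}
\end{equation}
where $*$ denotes a contraction. This says that $(\alpha,\omega,1)$ is
parallel for a linear connection on $\Lambda^1\oplus\Lambda^2\oplus\R$.
For an analytic connection, parallel germs can be continued along every
path. Moreover a vector extends to a parallel germ exactly when it is
annihilated by the curvature and all its covariant derivatives (see
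Nomizu~\cite{Nom}).

Einstein metrics are analytic in harmonic coordinates~\cite{DK}. For an
Einstein metric on a connected manifold $U$ we therefore have the
following.
\begin{enumerate}
\item If there is no Killing germ at one point, then there are no Killing
germs. In that case finitely many derivatives of the curvature already
have no common kernel at the point. So the property passes to Einstein
metrics on connected sets which are $C^\infty$ close near that point.
\item Suppose that there are no Killing germs, that $k$ is analytic, and
that $\delta^*\alpha=k$ is solvable on some non-empty open set. Then it
has a unique germ of solution at each point, and so a unique solution on
$U$.
\end{enumerate}

\begin{lem}\label{lem:seed}
There is an Einstein metric on a ball in $\R^n$ with no Killing germs.
\end{lem}

\begin{proof}
We first choose a $3$-jet $g=e+g_2+g_3$, with $g_j$ homogeneous of degree
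$j$. Choose $g_2$ so that the curvature operator at $0$ is diagonal, with
sectional curvatures $K_{ij}$ satisfying $\sum_{j\neq i}K_{ij}=\lambda$.
Adding a constant with alternating signs around a $4$-cycle of indices
preserves these sums. We can therefore arrange that $K_{il}\neq K_{jl}$
for all distinct $i,j,l$. For $\omega\in\mathfrak{so}(n)$ the tensor
$\omega\cdot\Rm(0)$ has components $\pm\omega_{ij}(K_{il}-K_{jl})$, so it
vanishes only if $\omega=0$. It is annihilated by the projection $\Theta$
onto the components with two or four distinct indices.

For distinct $i,j,a,b$ the tensors
\[ (x_i^3-3x_ix_j^2)(dx_a^2-dx_b^2),\qquad(3x_i^2x_j-x_j^3)\,dx_adx_b \]
are harmonic, trace free and divergence free, so their linearised Ricci
tensors vanish. In both cases $\Theta$ of the linearised curvature has the
form $x_iD$ with $D$ constant. In the first case $D$ is diagonal, with
alternating signs around the cycle $i,a,j,b$. In the second its only
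components, up to symmetries, are $D_{iajb}=D_{jaib}\neq0$. For fixed $i$
these tensors $D$ span a space of dimension at least
$2+2\binom{n-1}{3}\geq n$. Taking a linear combination, we can choose
$g_3$ so that
\[ \Theta(\nabla_X\Rm(0))=\sum X_iD_i \]
with $D_1,\dots,D_n$ independent. A Killing field of any metric with this
$3$-jet satisfies $\nabla_X\Rm+\omega\cdot\Rm=0$ at $0$, where $X$ and
$\omega$ are its value and derivative there. This forces first $X=0$ and
then $\omega=0$, so the field vanishes.

By construction $T(g)=O(|x|^2)$, and it remains to find an Einstein metric
with the same $3$-jet (cf. Gasqui~\cite{Gas}). On $\{x_n=0\}$ change the
data of $g$ by
\[ \Big(\phi\sum_{a<m}dx_a^2,\quad
\phi'\sum_{a<m}dx_a^2+\sum_{a<m}\beta_a\,dx_adx_m\Big). \]
From the formula for $L$ we see that near $0$ the constraints can be
solved for $\partial_m^2\phi$, $\partial_m\phi'$ and $\partial_m\beta_a$.
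The Cauchy-Kowalevski solution with zero initial values has
$\phi=O(|x|^4)$ and $\phi',\beta_a=O(|x|^3)$. Analytic data satisfying the
constraints are the data of an analytic Einstein metric $dt^2+h_t$
(Koiso~\cite{Koi}). Comparing the evolution equations, this metric differs
from $g$ by $O(|x|^4)$ in Gaussian coordinates.
\end{proof}

\section{Adding a sphere}\label{sec:sphere}

Let $N$ be a closed connected $n$-manifold. We call a metric on $N$
\emph{good} on a compact connected set $W$ if it is Einstein with no
Killing germs near $W$.

\begin{prop}\label{prop:sphere}
Suppose that $g$ is good on $W$, and let $\Sigma$ be the boundary of a
smoothly embedded closed ball, with $\Sigma\cap W\neq\emptyset$. Then
there are metrics which are good on $W\cup\Sigma$ and converge to $g$ in
$C^\infty$ on a fixed neighbourhood of $W$.
\end{prop}

We first set up the equation to be solved. Choose a compact connected
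smooth domain $W'$ on which $g$ is good, with $W$ in its interior and with
$\partial W'$ transverse to $\Sigma$. We may assume that $W'\neq N$. By
Proposition~\ref{prop:flexible} and~(\ref{eq:realise}) we can change $g$
away from $W'$ so that the constraints hold on $\Sigma$. Adding
$\psi(t/s)\,t^2(\Ric(g)-\lambda g)|_{T\Sigma}$ then makes the tangential
part of $\Ric(g)-\lambda g$ vanish on $\Sigma$, and again does not change
$g$ near $W'$. By~(\ref{eq:gauss}) we now have
\[ T(g)=0\quad\text{along }\Sigma. \]

Let $U\supset W'$ be a connected open set on which $g$ is Einstein. Let
$N_\pm$ be the two closed sides of $\Sigma$, and let $\Omega_\pm$ be the
complement in $N_\pm$ of the interior of $W'$. These are Lipschitz
domains. Since $N_\pm$ is connected and meets $W$, the interior of every
component of $\Omega_\pm$ meets $U$.

For a metric $g'$ and a $2$-tensor $k$, write $k^\sharp$ for the tensor
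density $k^{ij}dV_{g'}$. Let $p'$ be the conjugate exponent of $p$. For a
symmetric tensor density $\tau\in L^p(\Omega_\pm)$ define
$D_{g'}\tau\in W^{1,p'}(\Omega_\pm)^*$ by
\[ (D_{g'}\tau)(\alpha)=\int_{\Omega_\pm}\tau^{ij}\nabla^{g'}_i\alpha_j. \]
Thus $D_{g'}\tau=0$ means that $\tau$, extended by zero, is divergence
free on $N$. Let $\varphi_\epsilon$ be the flow of a vector field which
points into $N_+$ along $\Sigma$. For $g'\in W^{2,p}$ close to $g$, a
$1$-form $\xi\in W^{1,p}$ and $\tau_\pm\in L^p(\Omega_\pm)$, put
\[ \Psi_\epsilon(g',\xi,\tau_+,\tau_-)=
\begin{pmatrix}
\big(T(g')+\delta^*_{g'}\xi\big)^\sharp-(\varphi_\epsilon)_*\tau_+
-(\varphi_{-\epsilon})_*\tau_-\\
\dv_gg'\\
D_{\varphi_\epsilon^*g'}\,\tau_+\\
D_{\varphi_{-\epsilon}^*g'}\,\tau_-
\end{pmatrix}. \]
This takes values in
\[ L^p\times W^{1,p}\times W^{1,p'}(\Omega_+)^*\times W^{1,p'}(\Omega_-)^*.
\]
The unknown $\xi$ is included to take care of the Bianchi identity, in the
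spirit of DeTurck~\cite{DeT}.

Let $T_\pm$ be the restriction of $T(g)^\sharp$ to $\Omega_\pm$, and let
$x_0=(g,0,T_+,T_-)$. Since $T(g)$ vanishes on $W'$ and on
$\partial\Omega_\pm$, we have $\Psi_0(x_0)=0$. Moreover
$\Psi_\epsilon(x_0)\to0$ as $\epsilon\to0$. Each $\Psi_\epsilon$ is smooth
on a fixed ball about $x_0$, with derivatives bounded independently of
$\epsilon$. Write $\Lambda_\epsilon$ for its derivative at $x_0$. Then
$\Lambda_\epsilon\to\Lambda_0$ strongly, although not in norm.

Let $P$ be the derivative of $g'\mapsto T(g')^\sharp$ at $g$. It is
formally self-adjoint, being a multiple of the Hessian of the
Einstein-Hilbert action. At a covector $\theta\neq0$ the kernel of its
symbol consists of the symmetric products $\theta\odot\alpha$, and the
image consists of the tensors whose contraction with $\theta$ vanishes. It
follows that $P+(\delta^*\dv)^\sharp$ is elliptic, and that the
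Douglis-Nirenberg system
\begin{equation}\label{eq:stokes}
(h,\xi)\mapsto\big(Ph+(\delta^*\xi)^\sharp,\ \dv h\big)
\end{equation}
is Fredholm from $W^{2,p}\times W^{1,p}$ to $L^p\times W^{1,p}$.

\begin{lem}\label{lem:coker}
The adjoint $\Lambda_0^*$ is injective.
\end{lem}

\begin{proof}
An element of the kernel consists of $k\in L^{p'}$, $\gamma\in W^{-1,p'}$
and $\alpha_\pm\in W^{1,p'}(\Omega_\pm)$.

For a smooth vector field $X$ consider the variation
$(\mathcal{L}_Xg,0,\mathcal{L}_XT_+,\mathcal{L}_XT_-)$. It lies in the
domain, because $T_\pm$ extended by zero is Lipschitz. By diffeomorphism
invariance its image under $\Lambda_0$ is $(0,\dv\mathcal{L}_Xg,0,0)$. As
$g$ has no Killing fields, $\dv\mathcal{L}_Xg$ runs over all smooth
$1$-forms. Hence $\gamma=0$.

Varying $\tau_\pm$, $\xi$ and the metric now gives
\[ k=\delta^*\alpha_\pm\ \text{ on }\Omega_\pm,\qquad\dv k=0,\qquad Pk=F.
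\]
Here $F(h)=\sum_\pm\int T_\pm^{ij}\,\dot\Gamma^l_{ij}(h)\,(\alpha_\pm)_l$,
and $\dot\Gamma$ is the variation of the Levi-Civita connection. We can
integrate by parts without a boundary term, since $T_\pm$ vanishes on
$\partial\Omega_\pm$. So $F$ is in $L^{p'}$, and it vanishes on $U$. By
elliptic regularity $k\in W^{2,p'}(N)$, and $k$ is analytic on $U$.

By fact 2 of Section~\ref{sec:killing} there is a solution of
$\delta^*\alpha=k$ on $U$, and it agrees with $\alpha_\pm$ on
$U\cap\Omega_\pm$. We use it to extend $\alpha_\pm$ to $N_\pm$.
By~(\ref{eq:transport}) we have $\alpha_\pm\in W^{3,p'}(N_\pm)$. The
traces of $k$ and $\nabla k$ on $\Sigma$ from the two sides agree, so the
jump of $(\alpha,\omega)$ across $\Sigma$ solves the homogeneous form
of~(\ref{eq:transport}) along $\Sigma$. The jump vanishes on
$\Sigma\cap U$, and $\Sigma$ is connected, so it vanishes everywhere.

We thus have a global $\alpha\in W^{1,p'}(N)$ with
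$\dv\delta^*\alpha=\dv k=0$. It is smooth by elliptic regularity, and
integration by parts gives $\delta^*\alpha=0$. Therefore $\alpha=0$ and
$k=0$.
\end{proof}

\begin{lem}\label{lem:uniform}
There is a constant $C$ such that $\|y\|\leq C\|\Lambda_\epsilon^*y\|$ for
all $y$ and all small $\epsilon$.
\end{lem}

\begin{proof}
Otherwise there are $\epsilon_i\to0$ and
$y_i=(k_i,\gamma_i,\alpha_{+,i},\alpha_{-,i})$ of norm $1$, with
$\Lambda_{\epsilon_i}^*y_i\to0$. Consider the components dual to the
metric and to $\xi$. The contributions of the $\alpha_{\pm,i}$ are bounded
in $W^{-1,p'}$, and so precompact in $W^{-2,p'}$. Hence the images of
$(k_i,\gamma_i)$ under the adjoint of~(\ref{eq:stokes}) are precompact.
That operator is Fredholm, so a subsequence of $(k_i,\gamma_i)$ converges.

The components dual to $\tau_\pm$ show that
$\delta^*\alpha_{\pm,i}-\varphi_{\pm\epsilon_i}^*k_i\to0$ in
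$L^{p'}(\Omega_\pm)$. So $\delta^*\alpha_{\pm,i}$ converges. By Korn's
inequality
\[ \|\alpha\|_{W^{1,p'}}\leq C(\|\delta^*\alpha\|_{L^{p'}}+
\|\alpha\|_{L^{p'}}) \]
on the Lipschitz domain $\Omega_\pm$, a subsequence of $\alpha_{\pm,i}$
converges in $W^{1,p'}$. The limit of the $y_i$ has norm $1$ and lies in
the kernel of $\Lambda_0^*$, contradicting Lemma~\ref{lem:coker}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sphere}]
By Lemma~\ref{lem:uniform} each element $y$ of the target has a preimage
under $\Lambda_\epsilon$ of norm at most $2C\|y\|$. On a fixed small ball
about $x_0$ the derivative of $\Psi_\epsilon$ is within $1/(4C)$ of
$\Lambda_\epsilon$. As in Graves' theorem~\cite{Gra}, successive
corrections by such preimages halve the error at each step. For small
$\epsilon>0$ they converge to a zero $(g',\xi,\tau_+,\tau_-)$ of
$\Psi_\epsilon$ within distance $4C\|\Psi_\epsilon(x_0)\|$ of $x_0$.

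The density
$\tau=(\varphi_\epsilon)_*\tau_++(\varphi_{-\epsilon})_*\tau_-$ is weakly
divergence free for $g'$. So is $T(g')^\sharp$, because the Bianchi
identity extends to $W^{2,p}$ metrics by approximation. Pairing the first
equation with $\delta^*_{g'}\xi$, we find that $\delta^*_{g'}\xi=0$.
Therefore $T(g')^\sharp=\tau$. This vanishes outside the compact set
\[ \varphi_\epsilon(\Omega_+)\cup\varphi_{-\epsilon}(\Omega_-), \]
which is disjoint from $\Sigma$ and from a fixed neighbourhood of $W$.

Outside that set $g'$ solves the quasilinear elliptic system
\[ T(g')+\delta_g^*\dv_gg'=0, \]
so it is smooth there. Since $g'\to g$ in $W^{2,p}$ as $\epsilon\to0$,
interior estimates give convergence in $C^\infty$ near $W$. Using a
partition of unity we make $g'$ smooth on $N$, without changing it near
$W\cup\Sigma$. This set is connected, so by fact 1 of
Section~\ref{sec:killing} the metric is good on it for small $\epsilon$.
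\end{proof}

\section{Runge approximation}\label{sec:runge}

\begin{thm}\label{thm:runge}
Let $M$ be an open manifold of dimension $n\geq4$, and let $W\subset M$ be
a compact connected set such that $M\setminus W$ has no relatively compact
component. Let $g$ be a Riemannian metric near $W$ with
$\Ric(g)=\lambda g$ and with no Killing germs. Then $g$ is a limit on $W$,
together with all derivatives, of Riemannian metrics on $M$ satisfying the
same equation.
\end{thm}

\begin{proof}
Let $W_1\supset W$ be compact and connected. We first approximate $g$ by
metrics which are good on $W_1$. Let $N$ be the double of a compact
connected smooth domain with $W_1$ in its interior. Extend $g$ from a
neighbourhood of $W$ to a metric on $N$, and let $W'$ be a compact
connected neighbourhood of $W$ on which it is good. Cover the complement
of the interior of $W'$ by the interiors $E_1,\dots,E_l$ of smooth closed
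balls disjoint from $W$.

Any two points of $N$ lie on the boundary of a smooth ball, so for each
$i$ there is such a sphere meeting both $W'$ and $\partial E_i$. Starting
from $W'$, we use Proposition~\ref{prop:sphere} to add this auxiliary
sphere and then $\partial E_i$, for $i=1,\dots,l$. We obtain a metric $g'$
which is Einstein near $W'\cup\bigcup\partial E_i$, and is as close as we
like to $g$ on $W'$.

Apply Lemma~\ref{lem:shrink} to $Z=\supp T(g')$. It gives a diffeomorphism
$c$, equal to the identity near $W$, such that $c^*g'$ is Einstein outside
finitely many disjoint closed balls in $N\setminus W$. Every component of
$N\setminus W$ meets $N\setminus W_1$, since otherwise it would be a
relatively compact component of $M\setminus W$. So a diffeomorphism with
compact support in $N\setminus W$ moves these balls off $W_1$. The
resulting metric is Einstein near $W_1$ and equals $g'$ near $W$. It is
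therefore good on $W_1$, and close to $g$ on $W$.

Now exhaust $M$ by compact connected sets $W=W_0,W_1,\dots$, each in the
interior of the next, such that no $M\setminus W_j$ has a relatively
compact component. Such sets are obtained from any exhaustion by connected
smooth domains, by filling in those components. Fix $k$ and a small
$\eta>0$. Starting from $g_0=g$, choose inductively $g_{j+1}$ good on
$W_{j+1}$ and within $2^{-j}\eta$ of $g_j$ in $C^{k+j}$ on $W_j$, with
$g_{j+1}\geq(1-2^{-j-1})g_j$ there. The $g_j$ converge smoothly on compact
sets to a positive definite Einstein metric on $M$, which is within
$2\eta$ of $g$ in $C^k$ on $W$.
\end{proof}

\begin{thm}\label{thm:riem}
For every $\lambda\in\R$, every open manifold of dimension $n\geq4$ has a
Riemannian metric with $\Ric(g)=\lambda g$.
\end{thm}

\begin{proof}
Put the metric of Lemma~\ref{lem:seed} on a neighbourhood of a closed
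coordinate ball $W$. The complement of $W$ is connected and not relatively
compact, so Theorem~\ref{thm:runge} applies.
\end{proof}

\end{document}
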